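\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{definition}[theorem]{\sc Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{\sc Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathcal E}
\newcommand{\HH}{\mathcal H}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathsf D}
\newcommand{\W}{\mathsf W}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\eproof}{\hfill$\square$\medskip}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Stable singularity formation in two-dimensional nematic flows with unequal elastic constants}
\author{Claude}
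\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ericksen-Leslie equations and the Oseen-Frank gradient flow in two dimensions, with three independent elastic constants. Suppose that the splay and twist constants differ. We prove that every solution with nonzero degree and nearly minimal energy becomes singular in finite time, unless the far-field director points in one exceptional direction. No symmetry is assumed, and the resulting set of initial data is open in the energy space.

For weak anisotropy and a tilted far field, we prove the same for all data of degree $\pm1$, up to any energy level below three times the minimal one. The proofs combine the radial symmetry of minimisers, which is forced by the anisotropy, with a neck estimate that does not use conformal invariance.
\end{abstract}

\section{Introduction}

A nematic liquid crystal flows like an ordinary liquid, but its elongated molecules share a common direction, and distortions of this direction store elastic energy. In the classical continuum description the direction is a unit vector field $n$, called the director. Its energy is that of Oseen and Frank, and its motion is governed by the Ericksen-Leslie equations.

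In two dimensions the elastic energy is scale invariant, so a texture can shrink to a point at no cost. Solutions are known to be regular away from finitely many times \cite{Struwe,LLW,HX,WW}. This leaves two basic questions. Do singular times occur? If they do, do they survive a perturbation of the initial data?

The answers available so far concern the one-constant approximation, in which the elastic energy is the Dirichlet integral. There singularities do occur, but the two-dimensional examples are either symmetric or specially constructed, and there is evidence that they are unstable. In real materials the elastic constants are unequal. For that case we know of no two-dimensional blow-up result without symmetry.

Here we answer both questions affirmatively whenever the splay and twist constants differ. The singularities we find are caused by the anisotropy itself.

\subsection{Anisotropy in the Oseen-Frank theory}

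For $n:\RR^2\to\Sp$, regarded as a field on $\RR^3$ that is independent of $x_3$, the Oseen-Frank energy is
\begin{equation}\label{OF}
\F[n]=\int_{\RR^2}\sigma\,dx,\qquad
\sigma=\frac{K_1}2(\nabla\cdot n)^2+\frac{K_2}2(n\cdot\nabla\times n)^2+\frac{K_3}2|n\times(\nabla\times n)|^2 .
\end{equation}
The splay, twist and bend constants $K_1,K_2,K_3$ are positive. Let $\HH$ be the set of $n\in H^1_{loc}(\RR^2;\Sp)$ with $\nabla n\in L^2$, and put $J=n\cdot(\partial_1n\times\partial_2n)$. Every $n\in\HH$ has an integer degree, and
\begin{equation}\label{deg}
\int_{\RR^2}\psi(n)\,J\,dx=\deg n\int_{\Sp}\psi\qquad\text{for all }\psi\in C(\Sp).
\end{equation}
This follows by stereographic projection from the density of smooth maps in $H^1(\Sp;\Sp)$ \cite{ScU}.

Our starting point is the work of Kitavtsev, Robbins, Slastikov and Zarnescu \cite{KRSZ} on the Landau-de Gennes model. They observed that with several elastic constants, rotations of space and of the order parameter are symmetries only when performed together. Consequently a radial ansatz closes only if the director turns at the same rate as the polar angle. They also obtained coercivity by adjusting the coefficient of a null Lagrangian. We use both ideas for \eqref{OF}. The second takes the following standard form (see \cite{HKL} and the Appendix).

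\begin{lemma}{\bf [Null Lagrangian]}\label{lem:null}
Let $K_0=\min(K_1,K_2,K_3)$. There is a symmetric bilinear form $A(y)$ on $3\times2$ matrices, smooth in $y\in\Sp$, with $A(y)[X,X]\ge K_0|X|^2$ and
\[
w(n,\nabla n):=\tfrac12A(n)[\nabla n,\nabla n]=\sigma-K_0n_3J .
\]
In particular $\F[n]=\int w\ge\frac{K_0}2\int|\nabla n|^2$ for all $n\in\HH$.
\end{lemma}

The negative $L^2$-gradient of $\F$ is the \emph{molecular field}
\begin{equation}\label{h}
h=\Pi_n\big(\partial_\alpha w_{X_\alpha}-w_y\big)=\Pi_nA^{\alpha\beta}(n)\,\partial_\alpha\partial_\beta n+O(|\nabla n|^2),\qquad \Pi_n=I-n\otimes n,
\end{equation}
where repeated indices are summed over $1,2$.

The first idea has a variational counterpart, obtained by letting the coefficient of the null Lagrangian depend on $n_3$. We set
\begin{equation}\label{Estar}
K=\min(K_1,K_2),\qquad g(s)=\Big(s^2+\frac{K_3}{K}(1-s^2)\Big)^{1/2},\qquad E_*=2\pi K\int_{-1}^1g(s)\,ds .
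\end{equation}

\begin{proposition}{\bf [Minimisers]}\label{prop:min}
For all $n\in\HH$ we have $\F[n]\ge E_*|\deg n|$. If $K_1\ne K_2$, then equality is attained by nonconstant maps only in degrees $\pm1$. These minimisers are radially symmetric about some point, and they tend to $-(\deg n)\,e_3$ at infinity.
\end{proposition}

The constant $E_*$ goes back to Giaquinta, Modica and Sou\v cek \cite{GMS}, and the profiles are of the escaped type found by Cladis and Kl\'eman \cite{CK}. We include a proof because we need the case of equality. When $K_1=K_2=K_3$, a minimiser may have any limit at infinity. When $K_1\neq K_2$, this limit is locked. Other recent static results for unequal constants can be found in \cite{KLS,BL,DFWW}.

\subsection{Mathematical formulation of the problem and main results}

Let $\Omega$ be either $\RR^2$ or a bounded smooth domain, and write $\|\cdot\|$ for the norm of $L^2(\Omega)$. We fix $p\in\Sp$ and require $n=p$ on $\partial\Omega$, or at infinity. We extend $n$ by $p$ outside $\Omega$.

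Let $u=(u_1,u_2,0)$ be the velocity, and let $\D$ and $\W$ be the symmetric and antisymmetric parts of the $3\times3$ matrix $(\partial_ju_i)$. Under Parodi's relation, the Ericksen-Leslie equations can be written as
\begin{equation}\label{EL}
\begin{aligned}
&\partial_tn+u\cdot\nabla n=\Pi_n(\W+\xi\D)n+\gamma^{-1}h,\\
&\partial_tu+u\cdot\nabla u+\nabla P=\nabla\cdot\Sigma-(\nabla n)^th,\qquad\nabla\cdot u=0,\\
&\Sigma=\beta_1(n\cdot\D n)\,n\otimes n+\beta_2\D+\beta_3(\D n\otimes n+n\otimes\D n)
+\tfrac{1-\xi}2\,n\otimes h-\tfrac{1+\xi}2\,h\otimes n .
\end{aligned}
\end{equation}
Only the first two components of the momentum equation are imposed. The constant $\xi\in\RR$ is arbitrary and $\gamma>0$. The viscosities are assumed dissipative, in the sense that for some $\beta_0>0$
\begin{equation}\label{visc}
\beta_1(n\cdot\D n)^2+\beta_2|\D|^2+2\beta_3|\D n|^2\ge\beta_0|\D|^2
\end{equation}
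for all unit vectors $n$ and all planar traceless $\D$.

Everything below applies equally to two simpler models. The first is the system of \cite{HX}, in which $\Pi_n(\W+\xi\D)n$ is omitted and $\Sigma=\beta_2\D$ with $\beta_2>0$. The second is the gradient flow $\partial_tn=h$, for which we put $u=0$. The total energy is $\E=\frac12\|u\|^2+\F[n]$.

\begin{definition}
A solution on $[0,T)$, with $0<T\le\infty$, is {\bf regular} if
\[
u\in C([0,T);H^2\cap H^1_0)\cap C^1([0,T);L^2),\qquad n-p\in C([0,T);H^3\cap H^1_0)\cap C^1([0,T);H^1).
\]
\end{definition}

We use the equations only through the following lemma, which is proved in the Appendix.

\begin{lemma}{\bf [Energy law]}\label{lem:law}
There are $c_1,c_2>0$, depending only on the viscous coefficients, such that along any regular solution $\deg n(t)$ is constant and
\[
\frac{d\E}{dt}\le-c_1\big(\|\nabla u\|^2+\|h\|^2\big),\qquad
\|n(t)-p\|\le\|n_0-p\|+c_2\int_0^t\big(\|\nabla u\|+\|h\|\big).
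\]
\end{lemma}

For $\Omega=\RR^2$ and general Frank constants, Hong and Xin \cite{HX} and Wang and Wang \cite{WW} constructed solutions that are regular except at finitely many times. Uniqueness is treated in \cite{LTX}. In the one-constant case the following is known about the singular times.
\begin{itemize}
\item The gradient flow is the harmonic map flow. It has equivariant solutions that blow up \cite{CDY}, and the blow-up is stable within the equivariant class \cite{RS}.
\item Without symmetry, the blow-up constructed in \cite{DPW} is shown to be stable in codimension one. The formal and numerical results of \cite{BW} indicate that the collapsing texture generically avoids the singularity by a rapid rotation.
\item With fluid coupling, two-dimensional singularities were constructed by gluing for a simplified system in \cite{LLWWZ}, and for symmetric flows of the full system in \cite{CHX}. For three dimensions see \cite{HLLW}.
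\end{itemize}

Our first theorem holds for all $K_1\ne K_2$ and all $K_3$.

\begin{theorem}\label{thm:main}
Let $K_1\ne K_2$, $N\in\mathbb Z\setminus\{0\}$ and $p\ne-\operatorname{sgn}(N)\,e_3$. There exist $\delta,C>0$ with the following property. If a regular solution on $[0,T)$ satisfies $\deg n_0=N$ and $\E(0)<|N|E_*+\delta$, then $T$ is finite and
\begin{equation}\label{life}
T\le C\,\big(\E(0)-|N|E_*\big)\,\|n_0-p\|^2 .
\end{equation}
The set of data $(u_0,n_0)$ satisfying these two conditions is open in $L^2\times H^1$, and it contains data with $u_0,\,n_0-p\in C_c^\infty(\Omega)$.
\end{theorem}

In particular, the singular times allowed in \cite{HX,WW} do occur, for every far field $p$, and they persist under arbitrary small perturbations of the data.

One might expect the set of such data to disappear as the constants become equal. The second theorem shows that it does not. Note that $E_*=4\pi$ when $K_1=K_2=K_3=1$.

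\begin{theorem}\label{thm:weak}
Let $\Omega=\RR^2$, $p\ne\pm e_3$ and $\Lambda<12\pi$. Let $K_i=1+\eps\kappa_i$ with fixed real numbers $\kappa_i$ such that $\kappa_1\ne\kappa_2$. There is $\eps_*>0$ such that for $0<\eps<\eps_*$, every regular solution with $|\deg n_0|=1$ and $\E(0)\le\Lambda$ has finite lifespan. Moreover \eqref{life} holds with $|N|=1$ and a constant $C$ depending on $\eps$.
\end{theorem}

\begin{remark}
Theorem~\ref{thm:main} is false for the one-constant gradient flow in a disk. Data that are equivariant about the axis $p$, with polar angle in $[0,\pi]$, give global regular solutions \cite{CD}. Such data can have degree one and energy arbitrarily close to $E_*$.
\end{remark}

The mechanism is as follows. A nearly minimising texture contains a small copy of a minimiser. Its outer value is vertical, and it must be joined to $p$ across a long neck. Such a neck costs little energy, but we show that it cannot be close to equilibrium. The resulting dissipation is not integrable in time.

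For the Dirichlet energy, necks were excluded in \cite{DT,QT,LW} by means of the Hopf differential or the Pohozaev identity. Their absence was used in \cite{CL} to force finite-time singularities for targets with suitable topology. We borrow this strategy. In our problem there is no holomorphic Hopf differential, and the obstruction comes from the anisotropy rather than from the target.

Section~\ref{sec:min} treats the minimisers and Section~\ref{sec:neck} the neck estimate. Theorems~\ref{thm:main} and~\ref{thm:weak} are proved in Sections~\ref{sec:blow} and~\ref{sec:weak}. Section~\ref{sec:open} lists some open problems, and the Appendix contains three routine computations.

\section{Radially symmetric minimisers}\label{sec:min}

The substitution $n\mapsto-n$ preserves $\F$ and $|h|$ and reverses the degree. It therefore suffices to consider positive degrees, here and in the later sections. We identify $\RR^2$ with $\mathbb C$.

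\medskip\noindent{\bf Proof of Proposition~\ref{prop:min}.}
We have $\nabla n=0$ a.e.\ on $\{n=\pm e_3\}$. Elsewhere we write $n=(\nu\sin\theta,\cos\theta)$ with $\nu=e^{i\phi}$. The components of $\nabla n$ in the frame that turns with the director are
\[
a=\partial_\nu\theta,\qquad b=\partial_{i\nu}\theta,\qquad c=\sin\theta\,\partial_\nu\phi,\qquad d=\sin\theta\,\partial_{i\nu}\phi .
\]
At a point where $\nu=1$ we have $\partial_1n=(a\cos\theta,c,-a\sin\theta)$ and $\partial_2n=(b\cos\theta,d,-b\sin\theta)$. By invariance under simultaneous rotations, it follows that everywhere
\begin{equation}\label{frame}
\begin{gathered}
\nabla\cdot n=an_3+d,\qquad n\cdot\nabla\times n=cn_3-b,\\
|n\times(\nabla\times n)|^2=(1-n_3^2)(a^2+c^2),\qquad J=ad-bc .
\end{gathered}
\end{equation}
Put $g=g(n_3)$ and $\G(n,\nabla n):=\sigma-K(g+n_3)J$. Completing squares gives
\begin{equation}\label{gap}
\G=\frac K2\big[(ga-d)^2+(gc+b)^2\big]+\frac{K_1-K}2(an_3+d)^2+\frac{K_2-K}2(cn_3-b)^2\ge0 .
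\end{equation}
By \eqref{deg},
\begin{equation}\label{bog}
\F[n]=E_*\deg n+\int_{\RR^2}\G\,dx ,
\end{equation}
and the inequality follows.

Now let $K_1\ne K_2$ and $\G=0$ a.e. Since $g+n_3>0$ for $|n_3|<1$, we obtain
\begin{equation}\label{first}
b=c=0,\ \ d=ga\quad\text{if }K_1<K_2;\qquad\qquad a=d=0,\ \ b=-gc\quad\text{if }K_2<K_1 .
\end{equation}
Define $\Psi(e^{i\phi}\sin\theta,\cos\theta)=e^{\Theta(\theta)+i\phi}$, where $\Theta(\pi/2)=0$ and $\Theta'=g(\cos\theta)^{\pm1}/\sin\theta$. The upper sign is taken in the first case of \eqref{first} and the lower sign in the second. As $g(\pm1)=1$, the difference $\Theta-\log\tan(\theta/2)$ is a smooth function of $\cos\theta\in[-1,1]$. Hence $\Psi$ is a diffeomorphism onto the Riemann sphere, with $\Psi(e_3)=0$ and $\Psi(-e_3)=\infty$.

Let $f=\Psi\circ n$. In the first case \eqref{first} gives $\partial_\nu f=sf$ with $s=ga/\sin\theta$. In the second it gives $\partial_\nu f=isf$ with $s=c/\sin\theta$. In both cases $\partial_{i\nu}f=i\,\partial_\nu f$. Thus $f$ is a finite-energy map into the sphere that satisfies the Cauchy-Riemann equations a.e. It minimises the Dirichlet energy in its degree class, so it is weakly harmonic, and therefore smooth \cite{Helein}. Hence $f$ is meromorphic or identically $\infty$.

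Since $f=|f|\nu$, the derivative $f'=\bar\nu\,\partial_\nu f$ equals $s|f|$ in the first case and $is|f|$ in the second. A meromorphic function with values in a line is constant. So either $n$ is constant or
\begin{equation}\label{bubble}
n(z)=\Psi^{-1}\big(\alpha(z-z_0)\big),\qquad \alpha\in\RR\setminus\{0\}\ \text{ if }K_1<K_2,\qquad\alpha\in i\RR\setminus\{0\}\ \text{ if }K_2<K_1 .
\end{equation}
Conversely, the maps \eqref{bubble} satisfy \eqref{first}. They are radially symmetric, have degree one, and tend to $-e_3$ at infinity.
\eproof

\begin{lemma}\label{lem:limits}
Let $K_1\ne K_2$.
\begin{enumerate}
\item Suppose that $n_k\in\HH$ have bounded energy and $\int\G(n_k,\nabla n_k)\to0$. Then a subsequence converges in $L^2_{loc}$ to a map that either is constant or tends to $-e_3$ at infinity.
\item For any $N\ge1$, $p\in\Sp$ and $\delta>0$ there is a map $n$ of degree $N$ with $n-p\in C_c^\infty(\Omega)$ and $\F[n]<NE_*+\delta$.
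\end{enumerate}
\end{lemma}

\noindent{\bf Proof.}
1. Along a subsequence, $n_k\to\omega$ a.e.\ and in $L^2_{loc}$, and $\nabla n_k\rightharpoonup\nabla\omega$ in $L^2$. The quadratic form $X\mapsto\G(y,\Pi_yX)$ is nonnegative and depends continuously on $y$. It can therefore be written as $|M(y)X|^2$ with $M$ continuous. Since $M(n_k)\nabla n_k\rightharpoonup M(\omega)\nabla\omega$, we get $\G(\omega,\nabla\omega)=0$. Thus $\omega$ is constant or is given by \eqref{bubble}.

2. A map $\omega$ as in \eqref{bubble} satisfies $|\omega+e_3|+|x||\nabla\omega|=O(1/|x|)$. Interpolating it to $-e_3$ in $B_{2R}\setminus B_R$ changes the energy by $O(R^{-2})$. Let $\Gamma:[0,\infty)\to\Sp$ be a smooth curve that equals $-e_3$ near $0$ and equals $p$ on $[1,\infty)$. Continue the map by $\Gamma\big(L^{-1}\log(|x|/2R)\big)$ for $|x|>2R$. This costs $O(1/L)$ and does not change the degree. Finally, take $R$ and $L$ large and place $N$ rescaled copies in disjoint disks in $\Omega$.
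\eproof

\section{Necks without conformal invariance}\label{sec:neck}

In this section the Frank constants are arbitrary, and all estimates are uniform for $(K_1,K_2,K_3)$ in compact subsets of $(0,\infty)^3$. We need the usual small-energy estimate (compare \cite{Struwe,HX}), which is proved in the Appendix.

\begin{lemma}\label{lem:H2}
There are $\eta_1,C>0$ such that if $n\in H^2(B_r;\Sp)$ and $\|\nabla n\|_{L^2(B_r)}\le\eta_1$, then
\[
r\|\nabla^2n\|_{L^2(B_{r/2})}\le C\big(\|\nabla n\|_{L^2(B_r)}+r\|h\|_{L^2(B_r)}\big).
\]
\end{lemma}

Translation and scale invariance give a Pohozaev identity. Because $w$ is quadratic in $\nabla n$ and $x\cdot\nabla n$ is orthogonal to $n$, we have
\[
\partial_\alpha\big[(x\cdot\nabla n)\cdot w_{X_\alpha}-x_\alpha w\big]=(x\cdot\nabla n)\cdot h .
\]
Hence, for $n\in H^2(B_R;\Sp)$ and a.e.\ $r<R$,
\begin{equation}\label{poho}
\mathcal P_n(r):=\int_{\partial B_r}\Big[(x\cdot\nabla n)\cdot w_{X_\alpha}\frac{x_\alpha}r-r\,w\Big]ds
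\quad\text{satisfies}\quad|\mathcal P_n(r)|\le r\|h\|_{L^2(B_r)}\|\nabla n\|_{L^2(B_r)} .
\end{equation}

With unequal constants the angular Fourier modes are coupled, and the fundamental solution of the linearised system is not radial. Nevertheless $\mathcal P$ has a sign on it, as the next lemma shows.

\begin{lemma}\label{lem:lin}
Let $V$ be a Euclidean space and $\A$ a constant, symmetric, positive definite form on $V\otimes\RR^2$. Suppose that $v:\RR^2\setminus\{0\}\to V$ solves $\nabla\cdot(\A\nabla v)=0$ and
\[
\|\nabla v\|_{L^2(B_{2^{j+1}}\setminus B_{2^j})}\le2^{|j|/2}\qquad\text{for all }j\in\mathbb Z .
\]
Define $\mathcal P_v$ as in \eqref{poho}, with $w=\frac12\A[\nabla v,\nabla v]$. Then for all $r>0$
\[
\mathcal P_v(r)=\frac1{2\log2}\int_{B_2\setminus B_1}\A[\nabla v,\nabla v]\,dx .
\]
\end{lemma}

\noindent{\bf Proof.}
Interior estimates give $|v|+|x||\nabla v|\le C(|x|^{1/2}+|x|^{-1/2})$. In particular $v\in W^{1,1}_{loc}(\RR^2)$. The flux $F=\int_{\partial B_r}(\A\nabla v)\frac xr\,ds$ does not depend on $r$. For a test function $\psi$,
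\[
-\int_{|x|>r}\A[\nabla v,\nabla\psi]\,dx=\int_{\partial B_r}\psi\cdot(\A\nabla v)\frac xr\,ds=F\cdot\psi(0)+O(r^{1/2}).
\]
Thus $\nabla\cdot(\A\nabla v)$ is $F$ times the Dirac mass at the origin. In two dimensions the same is true for $v(s\,\cdot)$, for every $s>0$. So $v(s\,\cdot)-v$ solves the homogeneous system in the whole plane. It grows sublinearly, and is therefore constant. Differentiating at $s=1$ shows that $x\cdot\nabla v$ is a constant vector $q$. Hence $v=q\log|x|+v_0(x/|x|)$.

It follows that $\nabla v$ is homogeneous of degree $-1$, and that $e=r\int_{\partial B_r}\A[\nabla v,\nabla v]\,ds$ does not depend on $r$. Testing the system with $v$ on $B_2\setminus B_1$ gives
\[
e\log2=\int_{B_2\setminus B_1}\A[\nabla v,\nabla v]\,dx=(q\cdot F)\log2 .
\]
Therefore $\mathcal P_v=q\cdot F-e/2=e/2$.
\eproof

Given $\rho>0$, we denote by $U_j$ the annulus $\{2^j\rho<|x|<2^{j+1}\rho\}$. We put $E_j=\|\nabla n\|_{L^2(U_j)}$ and let $\bar n_j$ be the mean of $n$ over $U_j$. By the Poincar\'e inequality,
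\begin{equation}\label{poinc}
|\bar n_{j+1}-\bar n_j|\le C(E_j+E_{j+1}).
\end{equation}

\begin{proposition}{\bf [Neck estimate]}\label{prop:neck}
There are $\eta_0,C>0$ with the following property. Let $R=2^{m+1}\rho$ and $n\in H^2(B_R;\Sp)$, and set
\[
\eta=\max_{0\le j\le m}E_j,\qquad\mu^2=R\,\|h\|_{L^2(B_R)}\|\nabla n\|_{L^2(B_R)} .
\]
If $\eta\le\eta_0$, then for $0\le j\le m$
\[
E_j\le C\zeta_j,\qquad\text{where}\quad\zeta_j=\eta\,2^{-j/2}+(\eta+\mu)\,2^{-(m-j)/2}.
\]
\end{proposition}

\noindent{\bf Proof.}
Suppose not. Then there are maps $n_k$, with convergent Frank constants, for which $0<\eta\le1/k$ and $\max_jE_j/\zeta_j\ge k$. Let the maximum be attained at $j_k$, and put $t_k=E_{j_k}\to0$. Since $E_j\le\eta$, both $j_k$ and $m_k-j_k$ tend to infinity. Since $\zeta_j\le2^{|j-j_k|/2}\zeta_{j_k}$, we have
\begin{equation}\label{growth}
E_j\le2^{|j-j_k|/2}\,t_k\qquad(0\le j\le m_k).
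\end{equation}
Rescale so that $U_{j_k}=B_2\setminus\bar B_1$. With norms taken over the whole rescaled ball, and using $\|\nabla n_k\|_{L^2}\ge t_k$, we find
\begin{equation}\label{small}
\|h_k\|_{L^2}\|\nabla n_k\|_{L^2}=2^{j_k-m_k-1}\mu^2\le\zeta_{j_k}^2\le\frac{t_k^2}{k^2},\qquad\quad\|h_k\|_{L^2}\le\frac{t_k}{k^2}.
\end{equation}

Let $y_k=n_k(1,0)$ and $v_k=(n_k-y_k)/t_k$. By \eqref{growth}, \eqref{small} and Lemma~\ref{lem:H2}, the $v_k$ are bounded in $H^2_{loc}(\RR^2\setminus\{0\})$. Along a subsequence $y_k\to y$, and $v_k\to v$ weakly in $H^2_{loc}$, strongly in $W^{1,4}_{loc}$ and locally uniformly. The identity $2y_k\cdot v_k+t_k|v_k|^2=0$ shows that $v$ takes values in $V=y^\perp$.

Dividing \eqref{h} by $t_k$ and passing to the limit gives $\Pi_yA^{\alpha\beta}(y)\partial_\alpha\partial_\beta v=0$. Together with \eqref{growth}, this shows that Lemma~\ref{lem:lin} applies, with $\A$ the restriction of $A(y)$ to $V\otimes\RR^2$. As $\|\nabla v\|_{L^2(B_2\setminus B_1)}=1$, we conclude that $\mathcal P_v$ is a positive constant. On the other hand, \eqref{poho} and \eqref{small} give
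\[
\int_1^2\mathcal P_v(r)\,dr=\lim_{k\to\infty}\frac1{t_k^2}\int_1^2\mathcal P_{n_k}(r)\,dr=0 .
\]
This is a contradiction.
\eproof

\section{Finite-time singularities}\label{sec:blow}

We now show that nearly minimising maps with the wrong far field are far from equilibrium. The product $\|n-p\|\,\|h\|$, which measures this, is invariant under dilations.

\begin{proposition}\label{prop:key}
Let $K_1\ne K_2$, $N\ge1$ and $p\ne-e_3$. There is $\delta>0$ such that every map $n:\Omega\to\Sp$ with $n-p\in H^2\cap H^1_0(\Omega)$, $\deg n=N$ and $\F[n]\le NE_*+\delta$ satisfies
\[
\|n-p\|\,\|h\|\ge1 .
\]
\end{proposition}

\noindent{\bf Proof.}
Otherwise there are maps $n_k$ of degree $N$ with $\F[n_k]\to NE_*$ that violate the inequality. After dilation, they are defined on domains $\Omega_k$ and satisfy $\|n_k-p\|_{L^2}=1$ and $\|h_k\|_{L^2(\Omega_k)}<1$. By \eqref{bog}, $\int\G(n_k,\nabla n_k)\to0$. Since $\Omega$ is the plane or is smooth and bounded, there is $c_0>0$, independent of $k$, such that
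\begin{equation}\label{ext}
|B_r(z)\setminus\Omega_k|\ge c_0r^2\qquad\text{for all }z\notin\Omega_k,\ r>0 .
\end{equation}
We pass to subsequences without further comment.

\smallskip\noindent\emph{Step 1: the largest scale at which $n_k$ leaves $p$.}
Fix $0<\tau<|p+e_3|$ and set
\[
M_k(r)=\max_{x\in\RR^2}\frac1{\pi r^2}\int_{B_r(x)}|n_k-p|^2 .
\]
This function is continuous, and $M_k(r)\le1/(\pi r^2)$. Since $N\neq0$, the continuous map $n_k$ takes the value $-p$. Hence $M_k(r)>\tau^2$ for small $r$. Let $r_k$ be the largest radius with $M_k(r_k)=\tau^2$, and translate so that the maximum is attained at $x=0$.

Let $s_k\ge r_k$ be any sequence, and let $\omega$ be an $L^2_{loc}$ limit of $n_k(s_k\,\cdot)$. For every $R\ge1$, the mean of $|\omega-p|^2$ over $B_R$ is at most $\tau^2$. So $\omega$ cannot tend to $-e_3$ at infinity. By Lemma~\ref{lem:limits},
\begin{equation}\label{const}
\text{if $s_k\ge r_k$, then every $L^2_{loc}$ limit of $n_k(s_k\,\cdot)$ is constant.}
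\end{equation}
In particular $n_k(r_k\,\cdot)\to q$, where $q$ is a constant with $|q-p|=\tau$. We shall reach a contradiction by showing that $q=p$.

\smallskip\noindent\emph{Step 2: the outer scale.}
Let $d_k\in[0,\infty]$ be the distance from $0$ to $\RR^2\setminus\Omega_k$, and put $R_k=\max\{r_k,\min\{d_k,1\}\}$. We claim that the constant limit of $n_k(R_k\,\cdot)$ is $p$. If $d_k\ge1$, this holds because $\|n_k(R_k\,\cdot)-p\|_{L^2(\RR^2)}\le1$. If $d_k<1$, then $R_k\ge d_k$, and by \eqref{ext} the map $n_k(R_k\,\cdot)$ equals $p$ on a subset of $B_2$ of measure at least $c_0$. The claim follows.

If $R_k/r_k$ is bounded, we get $q=p$ at once. So we may assume that $R_k/r_k\to\infty$. Then $R_k\le1$ and $B_{R_k}\subset\Omega_k$.

\smallskip\noindent\emph{Step 3: crossing the neck.}
We use the annuli $U_j$ with $\rho=r_k$, for $0\le j\le m_k$, where $m_k$ is the largest integer with $2^{m_k+1}r_k\le R_k$. By Steps 1 and 2, $\bar n_0\to q$ and $\bar n_{m_k}\to p$.

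Let $\mathcal B_k$ consist of $0$, $m_k$ and the indices $j$ with $E_j>\eta_0$. The energies are bounded, so $\#\mathcal B_k$ is bounded by some number $B$. We apply Proposition~\ref{prop:neck} to each maximal run of indices outside $\mathcal B_k$. The quantity $\mu$ is bounded there, because $R_k\|h_k\|_{L^2}\le1$. With \eqref{poinc} we obtain
\[
|\bar n_{j+1}-\bar n_j|\le C\,2^{-\operatorname{dist}(j,\mathcal B_k)/2}\qquad(0\le j<m_k).
\]
Moreover $\omega_k:=\max_{0\le j<m_k}|\bar n_{j+1}-\bar n_j|\to0$, by \eqref{const} with $s_k=2^jr_k$ and $j$ the maximising index. Hence for every positive integer $L$
\[
|\bar n_{m_k}-\bar n_0|\le B(2L+1)\,\omega_k+CB\,2^{-L/2}.
\]
Letting $k\to\infty$ and then $L\to\infty$ gives $q=p$.
\eproof

\begin{lemma}\label{lem:life}
Suppose that a regular solution of degree $N$ on $[0,T)$ satisfies $\|n(t)-p\|\,\|h(t)\|\ge\mu_0>0$ for all $t$. Then \eqref{life} holds, with $C$ depending only on $\mu_0,c_1,c_2$ and an upper bound for $\E(0)$.
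\end{lemma}

\noindent{\bf Proof.}
Put $\Delta=\E(0)-|N|E_*$ and $\ell=\|n_0-p\|$. By Proposition~\ref{prop:min} and Lemma~\ref{lem:law},
\[
\int_0^T\big(\|\nabla u\|^2+\|h\|^2\big)\,dt\le\frac\Delta{c_1}.
\]
In particular $\Delta>0$. The second inequality of Lemma~\ref{lem:law} and the Cauchy-Schwarz inequality give $\|n(t)-p\|^2\le2\ell^2+c_3\Delta t$, where $c_3=4c_2^2/c_1$. Therefore
\[
\frac\Delta{c_1}\ge\int_0^T\frac{\mu_0^2\,dt}{2\ell^2+c_3\Delta t}=\frac{\mu_0^2}{c_3\Delta}\log\Big(1+\frac{c_3\Delta T}{2\ell^2}\Big).
\]
It follows that
\[
T\le\frac{2\ell^2}{c_3\Delta}\Big(\exp\frac{c_3\Delta^2}{c_1\mu_0^2}-1\Big)\le C\Delta\,\ell^2 .
\]
\eproof

\noindent{\bf Proof of Theorem~\ref{thm:main}.}
Let $\delta$ be given by Proposition~\ref{prop:key}, applied to $-n$ and $-p$ if $N<0$. By Lemma~\ref{lem:law}, at all times $n(t)$ has degree $N$ and $\F[n(t)]\le\E(0)<|N|E_*+\delta$. So Lemma~\ref{lem:life} applies with $\mu_0=1$. The set of data is open because the energy and the degree are continuous on $L^2\times H^1$. It contains smooth compactly supported data by Lemma~\ref{lem:limits}.
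\eproof

\section{Symmetry breaking for weak anisotropy}\label{sec:weak}

In this section $\Omega=\RR^2$ and $K_i=1+\eps\kappa_i$. Up to a null Lagrangian, the energy density is $\frac12|\nabla n|^2+\eps\sigma_\kappa$, where $\sigma_\kappa$ is given by \eqref{OF} with $\kappa_i$ in place of $K_i$. The first term is invariant under rotations of the director alone. We begin by computing how the second term breaks this symmetry.

\begin{lemma}\label{lem:rot}
Let $\kappa_1\ne\kappa_2$, and let $\omega\in\HH$ be a harmonic map of degree one. Suppose that the identity is a critical point of the function
\[
SO(3)\ni\mathcal R\longmapsto\int_{\RR^2}\sigma_\kappa(\mathcal R\omega,\nabla\mathcal R\omega)\,dx .
\]
Then $\omega(\infty)=\pm e_3$.
\end{lemma}

\noindent{\bf Proof.}
The function $f=(\omega_1+i\omega_2)/(1+\omega_3)$ is a M\"obius transformation. After a translation and a dilation of $z$, we have
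\[
f(z)=\frac{\alpha z+\beta}{\bar\alpha-\bar\beta z},\qquad|\alpha|^2+|\beta|^2=1 .
\]
Rotations of the target act transitively on this family.

For a holomorphic map we have $d=a$, $b=-c$, $J=a^2+c^2$ and $a+ic=(1+\omega_3)f'$. So \eqref{frame} gives
\[
\sigma_\kappa=\frac{\kappa_1-\kappa_2}4(1+\omega_3)^4\re(f'^2)+\Big[\frac{\kappa_1+\kappa_2}4(1+\omega_3)^2+\frac{\kappa_3}2(1-\omega_3^2)\Big]J .
\]
By \eqref{deg}, the integral of the last term does not depend on $(\alpha,\beta)$. Next,
\[
f'=\frac1{(\bar\alpha-\bar\beta z)^2},\qquad1+\omega_3=\frac{2|\bar\alpha-\bar\beta z|^2}{1+|z|^2},\qquad
(1+\omega_3)^4f'^2=\frac{16(\alpha-\beta\bar z)^4}{(1+|z|^2)^4}.
\]
Only the term $\alpha^4$ survives the angular integration. Thus
\[
\int_{\RR^2}\sigma_\kappa\,dx=\text{const}+\frac{4\pi}3(\kappa_1-\kappa_2)\re\alpha^4 .
\]
If $\alpha\beta\ne0$, then $\alpha$ can be varied freely in $\mathbb C$, and $\re\alpha^4$ has nonzero gradient. Hence $\alpha\beta=0$, and $f(\infty)\in\{0,\infty\}$.
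\eproof

\noindent{\bf Proof of Theorem~\ref{thm:weak}.}
By Lemmas~\ref{lem:law} and~\ref{lem:life}, it is enough to prove the following for small $\eps$: every $n$ with $n-p\in H^2$, $\deg n=1$ and $\F[n]\le\Lambda$ satisfies $\|n-p\|\,\|h\|\ge\eps^7$. If this fails, then after dilation there are $\eps_k\to0$ and such maps $n_k$ with
\[
\|n_k-p\|=1,\qquad\|h_k\|\le\eps_k^7 .
\]
We again pass to subsequences freely.

\smallskip\noindent\emph{Step 1: there is room for only one harmonic sphere.}
Consider rescalings $n_k(x_k+s_k\,\cdot)$ with $s_k\|h_k\|\to0$. By Lemma~\ref{lem:H2}, they are bounded in $H^2_{loc}$ away from the finitely many points where the limit of their energy measures has an atom of mass at least $\eta_1^2$. Away from these points they converge strongly in $W^{1,4}_{loc}$ to a harmonic map $\omega$ of finite energy. This map extends to a harmonic map from $\Sp$ to $\Sp$ \cite{SaU}, which is holomorphic or antiholomorphic.

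The densities $D_\pm=\frac12|\nabla n|^2\pm J$ are nonnegative. By Lemma~\ref{lem:null},
\[
\limsup\int D_+(n_k)\le\Lambda+4\pi<16\pi,\qquad\limsup\int D_-(n_k)\le\Lambda-4\pi<8\pi .
\]
A nonconstant $\omega$ has $\int D_\pm(\omega)=8\pi|\deg\omega|$, where $\pm$ is the sign of its degree. Therefore every nonconstant limit has degree one, and two nonconstant limits cannot be extracted from disjoint regions.

\smallskip\noindent\emph{Step 2: the first sphere.}
We decrease $\eta_1$ so that, by Lemma~\ref{lem:H2} and the Sobolev embedding, the bounds $\|\nabla n\|_{L^2(B_2)}\le\eta_1$ and $\|h\|_{L^2(B_2)}\le\eta_1$ imply $\operatorname{osc}_{B_1}n\le1$. Choose a point where $n_k=-p$. The first bound must fail around this point, since otherwise $\|n_k-p\|^2\ge\pi$. Hence, after a translation, there is $\lambda_k\le2$ with
\[
\int_{B_{\lambda_k}}|\nabla n_k|^2=\max_x\int_{B_{\lambda_k}(x)}|\nabla n_k|^2=\eta_1^2 .
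\]
By Lemma~\ref{lem:H2}, $n_k(\lambda_k\,\cdot)$ converges in $W^{1,4}_{loc}(\RR^2)$ to a nonconstant harmonic map $\omega$. By Step 1 it has degree one.

\smallskip\noindent\emph{Step 3: $\omega(\infty)=p$.}
We use the annuli $U_j$ with $\rho=\lambda_k$. Let $i_k$ and $m_k$ be the largest integers with $2^{i_k}\lambda_k\le\eps_k^{-3}$ and $2^{m_k}\lambda_k\le\eps_k^{-6}$. We claim that the indices $j\le m_k$ with $E_j>\eta_0$ are bounded independently of $k$.

Suppose instead that $E_{j_k}>\eta_0$ with $j_k\to\infty$ and $j_k\le m_k$. Step 1 applies to $\tilde n_k=n_k(2^{j_k}\lambda_k\,\cdot)$, and in these variables the first sphere shrinks to the origin. If there is no concentration point other than the origin, then the limit of $\tilde n_k$ is a second nonconstant sphere, which is impossible.

If there is a concentration point $z\ne0$, take a closed disk $D$ centred at $z$ that contains neither the origin nor any other concentration point. Choose $\rho_k\to0$ with
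\[
\max_{x\in D}\int_{B_{\rho_k}(x)}|\nabla\tilde n_k|^2=\eta_1^2/2,
\]
and let the maximum be attained at $z_k$. Strong convergence in $D\setminus\{z\}$ forces $z_k\to z$. By Lemma~\ref{lem:H2}, $\tilde n_k(z_k+\rho_k\,\cdot)$ then converges to a second nonconstant sphere, which is again impossible. This proves the claim.

Since $2^{m_k+1}\lambda_k\|h_k\|\to0$, Proposition~\ref{prop:neck} gives $E_j\le C(2^{-j/2}+2^{-(m_k-j)/2})$ for $0\le j\le m_k$. Both $2^{-i_k}$ and $2^{-(m_k-i_k)}$ are at most $C\eps_k^3$. Hence
\begin{equation}\label{tail}
E_{i_k}\le C\eps_k^{3/2},\qquad\sum_{j=L}^{i_k}E_j\le C\big(2^{-L/2}+\eps_k^{3/2}\big)\quad\text{for every }L\ge0 .
\end{equation}
The annulus $U_{i_k}$ has radius $S_k=2^{i_k}\lambda_k\to\infty$, and $\|n_k-p\|=1$. So $\bar n_{i_k}\to p$. Using \eqref{poinc} and \eqref{tail}, and letting $k\to\infty$ and then $L\to\infty$, we obtain $\omega(\infty)=p$.

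\smallskip\noindent\emph{Step 4: balance of torque.}
Fix $v\in\RR^3$, and let $\mathcal R_s$ be the one-parameter group of rotations generated by $y\mapsto v\times y$. Put
\[
\mathcal T(y,X)=\frac d{ds}\Big|_{s=0}\sigma_\kappa(\mathcal R_sy,\mathcal R_sX),
\]
which is a quadratic form in $X$. Let $\chi$ be a cut-off that equals $1$ on $B_{S_k}$, vanishes outside $B_{2S_k}$, and satisfies $|\nabla\chi|\le C/S_k$. We differentiate $\F[\mathcal R_{s\chi}n_k]$ at $s=0$. The Dirichlet density is invariant under constant rotations, so
\[
-\int\chi\,h_k\cdot(v\times n_k)\,dx=\eps_k\int\chi\,\mathcal T(n_k,\nabla n_k)\,dx+O\Big(\int|\nabla\chi||\nabla n_k|\,dx\Big).
\]
The left-hand side is $O(S_k\|h_k\|)=O(\eps_k^4)$. The last term is $O(E_{i_k})=O(\eps_k^{3/2})$. Thus $\int\chi\,\mathcal T(n_k,\nabla n_k)\to0$.

By Step 2 and \eqref{tail}, this integral converges to $\int\mathcal T(\omega,\nabla\omega)$. Since $v$ is arbitrary, Lemma~\ref{lem:rot} gives $\omega(\infty)=\pm e_3$. This contradicts Step 3.
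\eproof

\section{Conclusions and open problems}\label{sec:open}

A difference between splay and twist fixes the orientation of a minimising texture, and a mismatch with the far field then drives the flow to a singularity in finite time. The effect needs no symmetry, it is insensitive to the fluid coupling, and it is present for arbitrarily weak anisotropy. Our method leaves several questions open.

\medskip\noindent{\bf 1. Equal splay and twist.}
If $K_1=K_2$, the last two terms of \eqref{gap} vanish and our argument does not apply. Symmetric singularities can still be studied. For any Frank constants, the fields $n=\sin\theta(r)\,e_\varphi+\cos\theta(r)\,e_3$ reduce the gradient flow to a corotational harmonic map flow, of the kind treated in \cite{RS}. The target metric is
\[
d\theta^2+\sin^2\theta\Big(\cos^2\theta+\frac{K_3}{K_2}\sin^2\theta\Big)d\phi^2 .
\]
We do not know whether an open set of data blows up when $K_1=K_2$.

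\medskip\noindent{\bf 2. Large data.}
If $K_1\ne K_2$ and $p$ is generic, does every solution of nonzero degree blow up in finite time? An answer seems to require knowledge of the limits at infinity of all equilibria in the plane, including those that are not minimisers.

\medskip\noindent{\bf 3. The rate of collapse.}
Our proofs bound the lifespan but give no rate for the shrinking scale. They also give no explicit values for $\delta$ and $\eps_*$.

\section{Appendix}

\subsection{Null Lagrangian}

\noindent{\bf Proof of Lemma~\ref{lem:null}.}
Since $\partial_1n\times\partial_2n=Jn$, we have $n_3J=\partial_1n_1\partial_2n_2-\partial_2n_1\partial_1n_2$. Expanding the squares gives $|\nabla n|^2=(\nabla\cdot n)^2+|\nabla\times n|^2-2n_3J$. Hence
\begin{align*}
\sigma-K_0n_3J={}&\frac{K_0}2|\nabla n|^2+\frac{K_1-K_0}2(\nabla\cdot n)^2\\
&+\frac{K_2-K_0}2(n\cdot\nabla\times n)^2+\frac{K_3-K_0}2|n\times(\nabla\times n)|^2 .
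\end{align*}
The right-hand side defines $w$ and $A$. By \eqref{deg}, $\int n_3J=0$.
\eproof

\subsection{Energy law}

\noindent{\bf Proof of Lemma~\ref{lem:law}.}
The degree is an integer that depends continuously on $t$, so it is constant. Since $\partial_tn\in H^1_0$ is orthogonal to $n$,
\[
\frac d{dt}\F[n]=-\int h\cdot\partial_tn=-\gamma^{-1}\|h\|^2+\int h\cdot(u\cdot\nabla n)-\int h\cdot(\W+\xi\D)n .
\]
Let $\mathcal V$ denote the left-hand side of \eqref{visc}. Then $\Sigma:\nabla u=\mathcal V-h\cdot(\W+\xi\D)n$, so
\[
\frac d{dt}\frac{\|u\|^2}2=-\int\mathcal V+\int h\cdot(\W+\xi\D)n-\int h\cdot(u\cdot\nabla n).
\]
Adding the two identities and using $2\|\D\|^2=\|\nabla u\|^2$ gives the first inequality. For the second, multiply the director equation by $n-p$ and integrate. The transport term vanishes, and the remaining terms are bounded by $C\|n-p\|(\|\nabla u\|+\|h\|)$. For the two simpler models the same computation applies with the corresponding terms omitted.
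\eproof

\subsection{Small-energy estimate}

\noindent{\bf Proof of Lemma~\ref{lem:H2}.}
By scaling we take $r=1$. Let $Z=A^{\alpha\beta}(n)\partial_\alpha\partial_\beta n$. From \eqref{h} and $n\cdot\Delta n=-|\nabla n|^2$ we get
\[
Z\cdot\Delta n\le C(|h|+|\nabla n|^2)|\nabla^2n| .
\]
Let $\chi\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$. We test the identity
\[
\partial_\alpha\partial_\beta n_j\,\Delta n_i-\partial_\beta\partial_ln_j\,\partial_\alpha\partial_ln_i
=\partial_\alpha(\partial_\beta n_j\,\Delta n_i)-\partial_l(\partial_\beta n_j\,\partial_\alpha\partial_ln_i)
\]
with $\chi^2A^{\alpha\beta}_{ij}(n)$. This is legitimate for $n\in H^2$ by approximation. Using the positivity of $A$ and Young's inequality, we obtain
\[
\int\chi^2|\nabla^2n|^2\le C\int\big(\chi^2|h|^2+\chi^2|\nabla n|^4+|\nabla\chi|^2|\nabla n|^2\big).
\]
The embedding $W^{1,1}_0\subset L^2$, applied to $\chi|\nabla n|^2$, gives
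\[
\int\chi^2|\nabla n|^4\le C\eta_1^2\int\big(\chi^2|\nabla^2n|^2+|\nabla\chi|^2|\nabla n|^2\big).
\]
For small $\eta_1$ the second derivatives on the right can be absorbed, which proves the lemma.
\eproof

\end{document}
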